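\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title{Classification of modules for biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finite-dimensional indecomposable modules for all biserial algebras over an algebraically closed field. These algebras are known to be tame by a degeneration argument, which does not produce the modules, and the classical lists cover only the special biserial ones. The answer is again given by strings and bands, with two changes: certain infinite sequences of subwords are forbidden, and the action of the arrows is twisted along certain periodic parts of a word. The proof uses functorial filtrations in which each arrow is represented by two different linear maps. It follows that a biserial algebra is either domestic or of exponential growth.
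\end{abstract}
\maketitle

\section{Introduction}
A finite-dimensional algebra is \emph{biserial} \cite{F} if the radical of each indecomposable projective left or right module is a sum of two uniserial submodules whose intersection is simple or zero. We work with the following presentation of such algebras.

Let $k$ be a field and $Q$ a finite quiver. Paths are composed from right to left, so the \emph{initial} arrow of a path is on the right and the \emph{final} arrow is on the left. Suppose given functions $\sigma,\tau$ from the arrows to $\{\pm1\}$, such that $\sigma$ separates arrows with the same tail and $\tau$ separates arrows with the same head. A path $ca$ of length two is \emph{good} if $\sigma(c)=\tau(a)$ and \emph{bad} otherwise. A path of any length is good if it has no bad subpath.

Suppose also that some of the arrows are declared to be \emph{deformed}, and that each deformed arrow $a$ comes with
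\begin{itemize}
\item[(a)] a non-trivial good path $w_a$, with the same head and tail as $a$, whose initial and final arrows are different from $a$, and
\item[(b)] a non-zero scalar $\omega_a\in k$.
\end{itemize}
We call $a,b$ \emph{twins} if $w_a=b$ and $w_b=a$, and in this case we require $\omega_a\omega_b\ne1$. Put $\hat a=a-\omega_aw_a$ if $a$ is deformed and $\hat a=a$ if not, and define
\[
\Lambda=kQ/(c\hat a:\text{$ca$ is a bad path}).
\]
This algebra may be infinite dimensional. We consider left modules which are \emph{nilpotent}, that is, killed by all sufficiently long paths. The following is \cite[Corollary 3]{VC}, applied to the opposite algebra.

\begin{thm}[Vila-Freyer and Crawley-Boevey]
\label{t:VC}
Over an algebraically closed field, the basic biserial algebras are exactly the algebras $kQ/\mathfrak a$, with $\mathfrak a$ an admissible ideal containing the defining relations of some $\Lambda$ as above.
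\end{thm}

If no arrow is deformed, then $\Lambda$ is a string algebra in the sense of \cite{CB}, and its finite-dimensional quotients are special biserial.

\subsection*{Words and ladders}
A \emph{letter} is an arrow $a$ (\emph{direct}) or a symbol $a^{-1}$ (\emph{inverse}), whose head and tail are those of $a$ interchanged. A \emph{word} $C$ has \emph{positions} $i$ running through an interval in $\Z$, a vertex $v_i$ at each position, and a letter $C_i$ with head $v_{i-1}$ and tail $v_i$ between positions $i-1$ and $i$. Two consecutive letters may not be mutually inverse, nor form a bad path or the inverse of one. Words are \emph{equivalent} if they differ by a shift of positions and possibly inversion.

If $C_i=a$, the \emph{top} of this letter is position $i$ and its \emph{bottom} is $i-1$. If $C_i=a^{-1}$ it is the other way round. A \emph{run} is a maximal subword whose letters are all direct or all inverse.

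A \emph{rung} of a deformed arrow $a$ is an occurrence of $w_a$ as a subword of $C$ or $C^{-1}$. It too has a top and a bottom. A \emph{ladder} is a maximal sequence of rungs of $a$, each separated from the next by the single letter $a^{-1}$. Thus a finite ladder is a subword
\[
w_a\,a^{-1}\,w_a\,a^{-1}\cdots a^{-1}\,w_a
\]
of $C$ or $C^{-1}$, and we always read it in this direction. It is preceded by $a^{-1}$, by a direct letter, or by nothing, and the same possibilities can follow it.

We call $C$ \emph{admissible} if no ladder is both preceded and followed by direct letters. In other words, neither $C$ nor $C^{-1}$ has a subword
\[
c\,w_a\,(a^{-1}w_a)^j\,x\qquad(j\ge0,\ \text{$c$ and $x$ arrows}).
\]
A \emph{string} is a finite admissible word. A \emph{band} is an admissible periodic word, infinite in both directions, which has both direct and inverse letters. A ladder in a string or band is \emph{twisted}, as are its rungs, if it is preceded by a direct letter, or if it is preceded by nothing and followed by $a^{-1}$.

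\subsection*{String and band modules}
For a string or band $C$, let $M(C)$ have a basis $z_i$ indexed by the positions, with $z_i$ at the vertex $v_i$. For an arrow $a$, let $a^0$ be the linear map which sends the top of each letter $a^{\pm1}$ to its bottom and kills the other basis elements. Let $\theta_a$ be the map which does the same for the twisted rungs of $a$. We let $a$ act as
\begin{equation}
\label{e:action}
a=a^0+\omega_a\theta_a,
\end{equation}
the second term being absent if $a$ is not deformed. This makes $M(C)$ a nilpotent $\Lambda$-module (Lemma~\ref{l:module}). If $C$ is a string we call it a \emph{string module}.

If $C$ is a band of minimal period $n$, let $T$ act on $M(C)$ by $z_i\mapsto z_{i-n}$, and put $M(C,V)=M(C)\otimes_{k[T,T^{-1}]}V$. This is a \emph{band module} if $V$ is a finite-dimensional indecomposable $k[T,T^{-1}]$-module.

For example take $\Lambda=k\langle x,y\rangle/(xy-\omega x^2,\,yx-\psi y^2)$ with $\omega\psi\ne0,1$. Here $w_y=x$ and $w_x=y$, and the forbidden subwords are $xx(y^{-1}x)^jx$ and $yy(x^{-1}y)^jy$. For $C=xxy^{-1}x$ the non-zero actions are
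\[
xz_1=z_0,\quad xz_2=z_1,\quad xz_4=z_3,\quad yz_2=z_3+\omega z_1,\quad yz_4=\omega z_3 .
\]

Our main result holds over any field.

\begin{thm}
\label{t:main}
The string and band modules are indecomposable, and every finite-dimensional nilpotent $\Lambda$-module is a direct sum of them. No string module is isomorphic to a band module. Two string modules are isomorphic if and only if their words are equivalent. One has $M(C,V)\cong M(C',V')$ if and only if $C'$ is a shift of $C$ and $V'\cong V$, or $C'$ is a shift of $C^{-1}$ and $V'$ is isomorphic to $V$ with $T$ and $T^{-1}$ exchanged.
\end{thm}

The additional relations of a biserial algebra are easy to impose.

\begin{thm}
\label{t:biserial}
Let $A=kQ/\mathfrak a$, with $\mathfrak a$ an admissible ideal containing the defining relations of $\Lambda$. Call a good path \emph{excluded} if it is zero in $A$ or is proportional in $A$ to another non-zero good path. The finite-dimensional indecomposable $A$-modules are
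\begin{itemize}
\item[(i)] the string and band modules whose words contain no excluded path and no inverse of one, and
\item[(ii)] for each unordered pair $\pi\ne\pi'$ of good paths which are non-zero and proportional in $A$, one band module $M(C,V)$, where $C$ has period $\pi(\pi')^{-1}$ and $\dim V=1$.
\end{itemize}
\end{thm}

With Theorem~\ref{t:VC}, this classifies the modules for every biserial algebra over an algebraically closed field. In particular it gives a constructive proof of tameness, and it determines the growth.

\begin{cor}
\label{c:growth}
Suppose that $k$ is algebraically closed, and count up to equivalence the bands occurring in Theorem~\ref{t:biserial}(i). If there are none, $A$ has finite representation type. If there are finitely many, $A$ is domestic. Otherwise the number with period at most $n$ grows exponentially in $n$, and $A$ is not of polynomial growth.
\end{cor}

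The forbidden subwords can change the representation type. Take arrows $x\colon0\to1$, $a,b\colon1\to2$, $c\colon2\to3$ and $e\colon0\to3$, with relations $ax=0$ and $c(a-b)=0$. The only band has period $ba^{-1}$, so the algebra is domestic. It degenerates to the string algebra with relations $ax=ca=cbx=0$, which has the infinitely many bands $cb(a^{-1}b)^jxe^{-1}$, $j\ge1$.

Special biserial algebras were introduced by Skowro\'nski and Waschb\"usch \cite{SW}, who showed that biserial algebras of finite type are special. Their modules were classified in \cite{WW,BR}, following the work of Gelfand and Ponomarev \cite{GP} and Ringel \cite{Ri}. Crawley-Boevey \cite{CBt} proved that all biserial algebras are tame, by combining the structure theory of \cite{VC} with the degeneration theorem of Geiss \cite{G}. That argument gives no list of modules, and to our knowledge no list has been published for general biserial algebras.

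We use the functorial filtration method of \cite{GP,Ri}, in the form given in \cite{CB}, from which we also quote the Splitting Lemma. (For a recent extension in another direction see \cite{BC}.) The idea of using both sets of generators $a$ and $\hat a$ comes from the bisected presentations of \cite{VC}. We let direct letters act by $\hat a$ and inverse letters by $a$. The filtrations then exist as usual, but the refined functors need no longer be constant along a word. The main new step is the Comparison Lemma~\ref{l:compare}, which says exactly where they can change. They vanish on the forbidden subwords, and they decay along infinite ladders. As a result some finite-dimensional string modules are detected only by infinite words, which we introduce in \S\ref{s:words}.

\section{More about words}
\label{s:words}
Give the letter $a$ the sign $\tau(a)$ and the letter $a^{-1}$ the sign $-\sigma(a)$. Then $\ell\ell'$ is a word exactly when $\ell^{-1}$ and $\ell'$ have the same head and opposite signs. Let $\W_{v,\epsilon}$ consist of the finite or right-infinite words which begin with a letter of head $v$ and sign $\epsilon$, together with one trivial word. At each point such a word can be continued by at most one direct and at most one inverse letter. We order $\W_{v,\epsilon}$ lexicographically, with
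\[
\text{direct letter}<\text{end of the word}<\text{inverse letter}.
\]

A position $i$ in a word $G$ determines the words $B_i$ and $D_i$ read from $i$ to the left and to the right. Thus $D_i=G_{i+1}G_{i+2}\cdots$ and $B_i=G_i^{-1}G_{i-1}^{-1}\cdots$. They have head $v_i$ and opposite signs. No word is a shift of its inverse \cite[Lemma 2.1]{CB}. Hence each pair in $\W_{v,1}\times\W_{v,-1}$ arises from exactly one position in exactly one word, provided that we take one word from each equivalence class and count positions in a periodic word modulo the period.

For a deformed arrow $a$ we write $w=w_a$ and $\omega=\omega_a$ when no confusion can arise. We put
\[
\alpha_a=(a^{-1}w)^\infty,\qquad \beta_a=(w^{-1}a)^\infty,\qquad \delta_a=(wa^{-1})^\infty,
\]
and we write $L_a$ for the periodic word with period $wa^{-1}$. Observe that $B>\beta_a$ if and only if $B=(w^{-1}a)^jw^{-1}B'$ with $B'$ not beginning with a direct letter. Likewise $E<\alpha_a$ if and only if $E=(a^{-1}w)^jE'$ with $E'$ not beginning with an inverse letter. Also
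\begin{equation}
\label{e:monotone}
B<\beta_a\ \Rightarrow\ B<w^{-1}aB,\qquad D>\delta_a\ \Rightarrow\ D>wa^{-1}D,
\end{equation}
since otherwise one could iterate the opposite inequality.

\begin{lem}
\label{l:twins}
If $a$ and the initial arrow $b$ of $w_a$ are both deformed, then $\alpha_a\le\beta_b$, with equality only for twins.
\end{lem}

\begin{proof}
Both words begin with $a^{-1}$. If $w_b\ne a$, their second letters are direct and inverse respectively. If $w_b=a$, both begin with $a^{-1}b$. The third letter of $\beta_b$ is then inverse, while that of $\alpha_a$ is direct unless $w_a=b$.
\end{proof}

A finite ladder of $a$ is \emph{closed} if it is neither preceded nor followed by $a^{-1}$. In any word without closed ladders, we call a ladder twisted if it has a first rung and this rung is not preceded by $a^{-1}$. Equivalently, the word read from the top of any of its rungs, down that rung, is greater than $\beta_a$. For strings and bands without closed ladders this agrees with the earlier definition.

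A rung determines its arrow $a$ by either of its extreme letters, since $a$ is the other arrow with the same head, or with the same tail. This has two consequences. First, at most one ladder begins or finishes at a given end of a word. Second, a rung of another arrow which lies inside $w_a$ is preceded and followed there by direct letters. In particular,
\begin{equation}
\label{e:pure}
\text{an admissible ladder $w_a(a^{-1}w_a)^j$, or a band $L_a$, has no twisted rungs.}
\end{equation}

In a string $C$, each closed ladder reaches an end of $C$. A \emph{completion} of $C$ is obtained by continuing each closed ladder periodically to infinity beyond that end. If $C^{\pm1}$ is itself a ladder we continue it on one side only. In this case there are two completions: the \emph{standard} one, continued before the first rung, and the \emph{exceptional} one, continued after the last rung. In all other cases there is one completion, which we call standard.

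\begin{lem}
\label{l:completion}
A completion $G$ of a string $C$ has no closed ladders. The twisted rungs of $G$ with top in $C$ are the twisted rungs of $C$ if $G$ is standard, and are the rungs of the ladder $C^{\pm1}$ if $G$ is exceptional.
\end{lem}

\begin{proof}
Each run of $G$ is a run of $C$ or is an added run $a$ or $w_a$, up to inversion. Suppose that $G$ has a closed ladder. If its first or last rung is in an added run, then it is a proper subword of that run, so it lies inside $w_a$. This gives a forbidden subword of $w_a$, and hence of $C^{\pm1}$. Otherwise it is a closed ladder of $C$, and all of these have been continued.

Now let $a$ be deformed. Let $B$ and $\tilde B$ be the words read in $C$ and in $G$ from a position of $C$, and suppose that they have the head and sign of $\beta_a$. They compare in the same way with $\beta_a$ unless $B\ne\tilde B$ and $\beta_a$ begins with $B$, so assume this. If $B=(w^{-1}a)^jw^{-1}$, then the ladder which has been continued is the one read in $B$, and $\tilde B=\beta_a$. Otherwise the next letter of $\beta_a$ is inverse, so $B<\beta_a$. We claim that $\tilde B\le\beta_a$. This is clear if the next letter of $\tilde B$ is direct. If it is inverse, then $B=(w^{-1}a)^j$ and $\tilde B=B\alpha_b$ with $b$ the initial arrow of $w$, and $\alpha_b\le\beta_a$ by Lemma~\ref{l:twins}.

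Thus $\tilde B>\beta_a$ if and only if $B>\beta_a$ and the ladder concerned has not been continued before its first rung. With \eqref{e:pure}, this gives the second assertion.
\end{proof}

\section{Functorial filtration given by words}
Let $M$ be a finite-dimensional nilpotent $\Lambda$-module. We may replace $\Lambda$ by its quotient by a high power of the ideal $J$ generated by the arrows. By the condition on twins,
\begin{equation}
\label{e:basis}
\text{any choice of $a$ or $\hat a$, for each arrow $a$, gives a basis of $J/J^2$.}
\end{equation}
For a path $\pi$, let $\hat\pi$ be the corresponding product of the elements $\hat a$.

\begin{lem}
\label{l:identities}
\begin{itemize}
\item[(i)] If $ca$ is bad, then $caJ=0$.
\item[(ii)] If $\pi=\pi'b$ is a good path with initial arrow $b$, then $\hat\pi=\pi'\hat b$.
\item[(iii)] Suppose that $\pi$ has length at least two. Then $\hat\pi=\pi$, unless $w_b$ is a deformed arrow $a$. In that case $w_a=b\eta$ for some path $\eta$, and $\hat\pi=\pi(1-\omega_a\omega_b\eta)$. In all cases $\hat\pi M=\pi M$.
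\end{itemize}
\end{lem}

\begin{proof}
If $ax$ is good and $a$ is deformed, then $w_ax$ is bad at its first junction. Hence $w_a\hat x=0$ and $\hat a\hat x=a\hat x$. This gives (ii) by induction.

For (i) it suffices, by \eqref{e:basis}, to show that $ca\hat x=0$ for all arrows $x$. If $ax$ is bad, then $a\hat x=0$. If it is good, then $ca\hat x=c\hat a\hat x=0$.

For (iii) we may assume that $b$ is deformed. Then $\pi-\hat\pi=\omega_b\pi'w_b$, and the junction between $\pi'$ and $w_b$ is bad. By (i) this vanishes unless $w_b$ is an arrow $a$. Then $\pi'\hat a=0$, so $\pi'a$ is $0$ or $\omega_a\pi'w_a$, and $w_a$ has final arrow $b$. The factor $1-\omega_a\omega_b\eta$ is invertible on $M$.
\end{proof}

For a subspace $Y$ at the appropriate vertex, put $[a]Y=\hat aY$, and let $[a^{-1}]Y=a^{-1}Y$ be the inverse image under $a$. Define $[C]Y$ for a finite word $C$ by composition. For finite $C\in\W_{v,\epsilon}$ put
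\[
C^-=[Cy]M,\qquad C^+=[Cc^{-1}]0,
\]
where $y$ and $c^{-1}$ are the direct and inverse letters which can follow $C$. If one of these letters does not exist, use $[C]0$ or $[C]M$ respectively. For infinite $C$, let $C^-$ be the union of the $[C']0$ and $C^+$ the intersection of the $[C']M$, over the finite initial parts $C'$ of $C$. These chains stabilize, so $(\ell C)^\pm=[\ell]C^\pm$ always holds.

\begin{lem}[Covering property]
\label{l:cover}
One has $C^-\subseteq C^+$, and $C^+\subseteq D^-$ if $C<D$. Each non-zero element of $e_vM$ lies in $C^+\setminus C^-$ for some $C\in\W_{v,\epsilon}$.
\end{lem}

\begin{proof}
For finite $C$ the path $cy$ is bad, so $c\hat y=0$. Therefore
\[
[C]0=[Cy]0\subseteq[Cy]M=C^-\subseteq C^+=[Cc^{-1}]0\subseteq[Cc^{-1}]M=[C]M,
\]
with the obvious omissions if a letter does not exist. This gives the inclusions. An element of $[C]M\setminus[C]0$ lies in one of the three steps displayed. Starting with the trivial word, we either stop at a middle step or build an infinite word.
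\end{proof}

So for each $v$ and $\epsilon$ the distinct subspaces $C^\pm$ form a finite chain from $0$ to $e_vM$, each step of which is $C^-\subset C^+$ for some $C$.

Now fix a deformed arrow $a$, with $w=w'b$ for an arrow $b$, and drop the subscript from $\alpha_a,\beta_a,\delta_a$. If $w=b$ and $b$ is deformed, write $w_b=\zeta a$ and put $\gamma=1-\omega_a\omega_b\zeta$. In all other cases put $\gamma=1$. Then $\gamma$ is invertible on the space at the head of $a$.

\begin{lem}
\label{l:gamma}
\begin{itemize}
\item[(i)] $\gamma D^\pm=D^\pm$ for all $D$ with the head and sign of $\delta$.
\item[(ii)] $\gamma\hat aY=\hat aY$ if $Y\supseteq\Ker b$.
\item[(iii)] $\hat w\Ker a=\hat a\Ker a$.
\item[(iv)] $\hat am\in\gamma am-\omega\hat wm+\hat w\Ker a$ for all $m$.
\end{itemize}
\end{lem}

\begin{proof}
For (i) and (ii) we may assume that $\zeta$ is a non-trivial path. Then $\zeta^{-1}D$ is a word, and $\zeta^{-1}D\ge D$ because $(\zeta^{-1})^\infty$ is the largest word of this head and sign. Thus $\zeta D^\pm\subseteq D^\pm$. Also $w_b$ has the form $ay\cdots$ with $by$ bad, so $\zeta\hat aM=\hat w_bM\subseteq\hat a\Ker b$.

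(iii) The element $w-\hat w=w'(b-\hat b)$ lies in $\Lambda a$, so on $\Ker a$ we have $\hat a=-\omega w=-\omega\hat w$.

(iv) If $w=b$, then $\hat a=\gamma a-\omega\hat w$. Otherwise $\gamma=1$, and by Lemma~\ref{l:identities} the element $w-\hat w$ is zero or a multiple of $w\eta$, where $w=b\eta$ and $\eta$ is non-trivial. Now $w\eta M=\hat w\hat\eta M\subseteq\hat w\Ker a$.
\end{proof}

\begin{lem}[Comparison Lemma]
\label{l:compare}
\begin{itemize}
\item[(i)] If $B<\beta$, then $aB^\pm=\hat aB^\pm$. Moreover $a\beta^-=\hat a\beta^-$ and $a\beta^+\subseteq\hat a\beta^+$.
\item[(ii)] If $D>\delta$, then $a^{-1}D^\pm=\hat a^{-1}D^\pm$. Moreover $a^{-1}\delta^+=\hat a^{-1}\delta^+$ and $a^{-1}\delta^-\subseteq\hat a^{-1}\delta^-$.
\item[(iii)] $\delta^-\subseteq\hat a\alpha^-$ and $w\alpha^-\subseteq\hat a\alpha^-$. Consequently $\alpha^-\subseteq\beta^+$.
\end{itemize}
\end{lem}

\begin{proof}
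(i) The $B^\pm$ with $B<\beta$ form a chain $0=Y_0\subset\dots\subset Y_s=\beta^-$, and $wY_i\subseteq\hat aY_{i-1}$ by \eqref{e:monotone}. If $aY_{i-1}=\hat aY_{i-1}$, then $a$ and $\hat a$ agree on $Y_i$ modulo this subspace, so $aY_i=\hat aY_i$. The last assertion follows from $w\beta^+\subseteq\hat a\beta^+$.

(ii) The $D^\pm$ with $D>\delta$ form a chain $\delta^+=Y_0\subset\dots\subset Y_s$ ending with the whole space, and $\hat wa^{-1}Y_i\subseteq Y_{i-1}$ by \eqref{e:monotone}. For $m\in a^{-1}Y_i$, Lemma~\ref{l:gamma} therefore shows that $\hat am\in Y_{i-1}$ if and only if $am\in Y_{i-1}$. So $a^{-1}Y_i=\hat a^{-1}Y_i$ by descending induction. The last assertion follows from Lemma~\ref{l:gamma} and $\hat wa^{-1}\delta^-=\delta^-$.

(iii) The space $\alpha^-$ is the union of the increasing chain $Y_0=\Ker a$, $Y_j=a^{-1}\hat wY_{j-1}$. We show that $\hat wY_j\subseteq\hat aY_j$. For $j=0$ this is Lemma~\ref{l:gamma}(iii). For $j>0$, the space $\hat wY_{j-1}$ has the form $D^+$, so $\gamma aY_j\subseteq\hat wY_{j-1}\subseteq\hat aY_j$, and Lemma~\ref{l:gamma}(iv) completes the induction. Thus $\delta^-=\hat w\alpha^-\subseteq\hat a\alpha^-$. Since $a\alpha^-\subseteq\delta^-$ and $\omega w=a-\hat a$, also $w\alpha^-\subseteq\hat a\alpha^-$. This says that $\alpha^-\subseteq[w^{-1}a]\alpha^-$, so $\alpha^-\subseteq\beta^+$.
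\end{proof}

\section{Refined functors}
For a position $i$ in a word $G$, define
\[
X_i=B_i^+\cap D_i^+,\qquad X_i^-=(B_i^-\cap D_i^+)+(B_i^+\cap D_i^-),\qquad F_i=X_i/X_i^-.
\]
By the modular law $X_i^-=X_i\cap(B_i^-+D_i^-)$. Two chains of subspaces have a common adapted basis, so Lemma~\ref{l:cover} gives the following.

\begin{lem}
\label{l:count}
For each word $G$ up to equivalence and each position $i$ (modulo the period if $G$ is periodic), lift a basis of $F_i$ to $X_i$. The resulting elements form a basis of $M$. \qed
\end{lem}

Consider a letter $a^{\pm1}$ of $G$. Let $B$ and $D$ be the words read from its top and bottom, away from the letter. Then the pair of words at the top is $B,a^{-1}D$, and the pair at the bottom is $aB,D$. We say that the letter is
\begin{itemize}
\item \emph{regular} if $a$ is not deformed, or $B<\beta_a$, or $B>\beta_a$ and $D>\delta_a$;
\item \emph{monic} if $B=\beta_a$;
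\item \emph{epic} if $B>\beta_a$ and $D=\delta_a$;
\item \emph{null} if $B>\beta_a$ and $D<\delta_a$.
\end{itemize}
It is \emph{bent} if $a$ is deformed and $B>\beta_a$. It is \emph{doubly bent} if in addition $w_a$ is an arrow $b$, and the letter $b^{\pm1}$ with the same top is also bent. A doubly bent letter is regular, since $a^{-1}D>\beta_b\ge\alpha_a$. We attach to the letter the operator
\[
f=\begin{cases}
a&\text{(if it is not bent),}\\
\gamma^{-1}\hat a&\text{(if it is doubly bent),}\\
\hat a&\text{(otherwise).}
\end{cases}
\]

\begin{lem}
\label{l:cross}
\begin{itemize}
\item[(i)] $F_i=0$ if $i$ is the top or bottom of a rung in a closed ladder. In particular this holds at both ends of a null letter.
\item[(ii)] For a letter which is not null,
\begin{align*}
fB^-&=(aB)^-,& fB^+&\subseteq(aB)^+,\\
f^{-1}D^+&=(a^{-1}D)^+,& f^{-1}D^-&\supseteq(a^{-1}D)^-.
\end{align*}
The first inclusion is an equality unless the letter is monic, and the second unless it is epic.
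\item[(iii)] For such a letter, $f$ maps $X_{\rm top}$ to $X_{\rm bot}$ and $X^-_{\rm top}$ to $X^-_{\rm bot}$. Both maps are onto unless the letter is monic.
\item[(iv)] The induced map $F_{\rm top}\to F_{\rm bot}$ is bijective for a regular letter, injective for a monic letter, and surjective for an epic letter. It is bijective for a monic letter with $D\ge\delta_a$.
\end{itemize}
\end{lem}

\begin{proof}
(i) At the top the two words satisfy $B>\beta$ and $E<\alpha$, so $E^+\subseteq\alpha^-\subseteq\beta^+\subseteq B^-$. At the bottom they satisfy $D<\delta$ and $B'>a\beta$, so $D^+\subseteq\delta^-\subseteq\hat a\beta^+\subseteq(B')^-$.

(ii) This is the Comparison Lemma, together with Lemma~\ref{l:gamma}(i),(ii) for a doubly bent letter.

(iii) Use (ii) and the identity $f(Y\cap f^{-1}Y')=fY\cap Y'$. For an epic letter it remains to cover the summand $\hat aB^+\cap\delta^-$ of $X^-_{\rm bot}$. This lies in $\hat a\alpha^-$, and
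\begin{equation}
\label{e:small}
\alpha^-\subseteq B^-\cap\alpha^-\subseteq X^-_{\rm top}.
\end{equation}

(iv) Suppose that the letter is regular or monic, that $m\in X_{\rm top}$, and that $fm\in X_{\rm bot}^-$. Write $fm=fm'+y$ with $m'\in B^-\cap f^{-1}D^+$ and $y\in D^-$. Then $m'$ and $m-m'$ both lie in $X^-_{\rm top}$. This proves injectivity. If $D\ge\delta$, then $\hat a$ induces a surjection $F_{\rm top}\to F_{\rm bot}$ by Lemma~\ref{l:compare}(ii), so an injection must be bijective.
\end{proof}

For a null letter we use the zero map. Thus each word $G$ gives a representation $F_G(M)=(F_i)$ of a quiver with underlying graph a line, and $F_G$ is an additive functor of $M$.

A \emph{solution} on an interval of positions without null letters is a family $m_i\in e_{v_i}M$ with $fm_{\rm top}=m_{\rm bot}$ for each letter in the interval. Lemma~\ref{l:cross}(ii) gives the following two rules, and their mirror images for the $B_i$.
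\begin{itemize}
\item[(S1)] If $(m_i,m_{i+1})$ is a solution and $m_{i+1}\in D_{i+1}^+$, then $m_i\in D_i^+$.
\item[(S2)] Each $m_i\in D_i^-$ extends to a solution with $m_{i+1}\in D_{i+1}^-$.
\end{itemize}

\section{The modules given by words}
In this section, either $G$ is a band and $I=\Z$, or $G$ is a completion of a string $C$ and $I=[l,r]$ is the set of positions of $C$. Define $N=M(G,I)$, with basis $z_i$ ($i\in I$), by formula \eqref{e:action}, using the twisted rungs of $G$. It is $M(G)$ for a band, and by Lemma~\ref{l:completion} it is $M(C)$ for the standard completion. The bent letters are those $a^{\pm1}$ whose top is the top of a twisted rung of $a$.

There are three possibilities at an end $r$ of $I$. Either $G$ stops there, or the next letter is monic with bottom $r$, or it is epic with top $r$. We call the end \emph{free}, \emph{monic} or \emph{epic} accordingly, and similarly for $l$. For a path $\pi$ we write $\pi^0$ for the product of the maps $a^0$.

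\begin{lem}
\label{l:module}
$N$ is a nilpotent $\Lambda$-module, and a good path $\pi$ of length at least two acts as $\pi^0$.
\end{lem}

\begin{proof}
The top of a twisted rung is not the bottom of a letter, for otherwise the ladder would be closed. So all the $\theta_e$ vanish on the image of any arrow, and a path $\pi'a$ acts as $(\pi')^0(a^0+\omega_a\theta_a)$. This proves nilpotence, since the runs have bounded length.

If $ea$ is good, then $e^0\theta_a=0$, which gives the assertion about good paths. If $ca$ is bad, then $c^0a^0=0$. Moreover $c^0\theta_a=(cw_a)^0$, because every rung preceded by $c$ is twisted. Hence $c\hat a$ acts as zero.
\end{proof}

It follows that on $N$
\begin{equation}
\label{e:hat}
\hat a=a^0+\omega_a(\theta_a-w_a^0)-\omega_a\omega_b\theta_b,
\end{equation}
where the last term is present only if $w_a$ is a deformed arrow $b$. Let $z_i^*$ denote the coefficient of $z_i$.

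\begin{lem}
\label{l:solution}
For a letter in $I$ with top $i$ and bottom $j$, one has $fz_i=z_j$ and $z_j^*f=z_i^*$. At an epic end $r$, with next letter $a^{-1}$, one has $\hat az_r=0$.
\end{lem}

\begin{proof}
If $j$ is the bottom of a rung of $a$, then the letter precedes this rung, and the rung is twisted exactly when the letter is bent. For a letter which is not bent, this gives $z_j^*\theta_a=0$. Also $\theta_az_i=0$, so both formulas hold.

For a bent letter it gives $z_j^*(\theta_a-w^0)=0$, and clearly $(\theta_a-w^0)z_i=0$. Since $i$ is not the bottom of a letter, a rung of $b$ with bottom $j$ must consist of our letter alone. So the last term of \eqref{e:hat} contributes nothing unless the letter is doubly bent. In that case $\theta_bz_i=\zeta z_j$, so $\hat az_i=\gamma z_j$. For twins, $\gamma$ is a scalar and $z_j^*\hat a=\gamma z_i^*$. Otherwise $z_j^*\hat a=z_i^*$. Then $z_j^*$ also kills $\zeta^n\hat aN=(\zeta^na)^0N$ for $n\ge1$, so $z_j^*\gamma^{-1}\hat a=z_i^*$.

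The last assertion is immediate from \eqref{e:hat}.
\end{proof}

\begin{lem}
\label{l:map}
Let $(m_i)_{i\in I}$ be a solution in $M$ with $m_i\in X_i$. Suppose that $\hat am_i=0$ at each epic end $i$, where $a^{\pm1}$ is the adjacent letter outside $I$. Then $z_i\mapsto m_i$ defines a homomorphism $\phi\colon N\to M$.
\end{lem}

\begin{proof}
Fix $i$, and let $a$ be an arrow with tail $v_i$. We find an operator $f_a$ with $\phi(f_az_i)=f_am_i$. If $i$ is the top of a letter $a^{\pm1}$ in $I$, take the operator of that letter. If $i$ is the top of such a letter outside $I$, it is an epic end, and we take $\hat a$. Otherwise take $a$. In this last case $am_i=0$ because $m_i\in X_i$, and $az_i=0$ because $G$ has no closed ladders.

By \eqref{e:basis} the $f_a$ generate $Je_{v_i}$ as a left module. Let the height of $z_i$ be the largest length of a path $\pi$ with $\pi^0z_i\ne0$. Each $f_az_i$ is zero or a basis element of smaller height. Hence $\phi(\lambda z_i)=\lambda m_i$ for all $\lambda\in\Lambda$, by induction on the height.
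\end{proof}

\section{Periodic words}
In a periodic word there are no epic letters, and every monic letter has $D=\delta_a$. So all the maps in $F_G(M)$ are bijective, or go between zero spaces. Therefore $F_G(M)=0$ if $G$ has a closed ladder. It is also zero if all letters of $G$ are direct or all are inverse, by nilpotence. Thus we may suppose that $G$ is a band, say of period $n$. Transport from position $0$ to position $-n$ then makes $F_0$ a $k[T,T^{-1}]$-module.

If $G=L_a$, then by \eqref{e:pure} the arrows act on $M(G,V)$ without twisting, and $w_a^{-1}a$ acts as $T^{\pm1}$ on the copy of $V$ at the top of a rung. We call $V$ \emph{ordinary} if this operator does not have the eigenvalue $\omega_a$, nor the eigenvalue $\omega_b^{-1}$ in case $a$ has a twin $b$. For bands not equivalent to any $L_a$, every $V$ is called ordinary.

For the exceptional completion of $w_a(a^{-1}w_a)^j$, the operator $w_a^{-1}a$ acts on the tops of the rungs as a Jordan block of size $j+1$ with eigenvalue $\omega_a$. This proves the following.

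\begin{lem}
\label{l:exceptional}
The band modules with $V$ not ordinary correspond bijectively, up to the equivalences in Theorem~\ref{t:main}, to the exceptional completions $(G,I)$. Corresponding modules are isomorphic. \qed
\end{lem}

\begin{pro}
\label{p:band}
Let $G$ be a band.
\begin{itemize}
\item[(i)] The module $V=F_0(M)$ is ordinary. There is a homomorphism $M(G,V)\to M$ which maps each $z_i\otimes V$ isomorphically to a complement of $X_i^-$ in $X_i$.
\item[(ii)] Any ordinary $V$ embeds in $F_0(M(G,V))$.
\end{itemize}
\end{pro}

The proof needs a lemma for each of the two kinds of band.

\begin{lem}
\label{l:truncate}
Suppose that the band $G$ is not equivalent to any $L_a$.
\begin{itemize}
\item[(i)] Each $m_0\in D_0^-$ extends to a solution $(m_i)_{i\ge0}$ which is eventually zero.
\item[(ii)] Let $(m_i)_{i\ge0}$ be a solution such that $cm_i=0$ whenever $G_{i+1}$ is direct and $c^{-1}$ has the same head and sign. Then $m_0\in D_0^+$.
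\end{itemize}
\end{lem}

\begin{proof}
All letters of $G$ are regular. Given $s$, put $E_i=G_{i+1}\cdots G_s$. Suppose that for $0<i\le s$:
\begin{itemize}
\item[(a)] $E_i<\beta_a$ whenever $G_i=a$ is deformed but not bent, and
\item[(b)] $E_i>\delta_a$ whenever $G_i=a^{-1}$ is bent.
\end{itemize}
Then, by Lemmas~\ref{l:gamma} and~\ref{l:compare}, $E_0^+$ is the set of terms $m_0$ of solutions on $[0,s]$ with $m_s\in E_s^+$. The inequalities (a) and (b) do hold with $D_i$ in place of $E_i$.

(i) Some inverse letter of $G$ is not bent. Suppose otherwise. Then every inverse letter is preceded by a rung, so is a run by itself. The ladder preceding a letter $a^{-1}$ is finite and twisted, so is followed by $a^{-1}$. After that comes a direct run shorter than $w_a$, and then a bent letter $e^{-1}$. Thus $w_e$ is shorter than $w_a$, and this cannot go on for ever.

Choose $s$ with $G_{s+1}$ inverse and not bent. Then $E_i<D_i$, so (a) holds. If (b) failed, we would have $E_i=(wa^{-1})^jw$, and $G_{s+1}=a^{-1}$ would be bent. Now a solution with $m_s\in E_s^+$ can be extended by zero, and $D_0^-=E_0^+$ for large $s$ of this kind.

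(ii) Since $G$ is not equivalent to any $L_a$, we can choose $s$ with $G_{s+1}=e$ direct and not preceded by $ew_e^{-1}$. Then $E_i>D_i$, so (b) holds. If (a) failed, we would have $E_i=(w^{-1}a)^jw^{-1}$ and $e=a$, contrary to the choice of $s$. By hypothesis $m_s\in E_s^+$. So $m_0\in[E_0]M$ for arbitrarily large $s$.
\end{proof}

Now let $G=L_a$ be a band, with position $0$ at the top of a rung. Put $w^*=\hat w$ if $a$ has a twin and $w^*=w$ if not. Consider the Kronecker module formed by the maps $a$ and $w$ on $M$, and decompose it into indecomposables. In the source space, let $U$ be the sum of the regular summands on which $a$, $\hat a$, $w$ and $w^*$ are all bijective.

\begin{lem}
\label{l:kronecker}
$X_0=X_0^-\oplus U$.
\end{lem}

\begin{proof}
The two words at position $0$ are $\beta$ and $\alpha$. In the source space let $K$ be the sum of the preinjective summands. For $g$ in the pencil spanned by $a$ and $w$, let $K_g$ be the sum of the regular summands on which $g$ is singular. If $g,h$ is a basis of the pencil, Kronecker's normal forms show that $\bigcup_n(g^{-1}h)^n0=K\oplus K_g$, and that $\bigcap_n(g^{-1}h)^nM$ is the sum of $K$ and the regular summands not in $K_h$. Taking $g=w$ and $h=\hat a$, we obtain $\beta^-$ and $\beta^+$.

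We have $\hat wE^\pm=w^*E^\pm$ for all $E\le\alpha$. For twins this is trivial. Otherwise apply Lemma~\ref{l:compare}(i) to the arrows of $w$ in turn, using Lemma~\ref{l:twins} for the initial one. Hence $\alpha^-=K\oplus K_a$ and $\alpha^+\subseteq\bigcap_n(a^{-1}w^*)^nM$. It follows that $X_0\subseteq(\beta^-+\alpha^-)\oplus U$ and $U\subseteq\beta^+$.

It remains to show that $U\subseteq\alpha^+$, and for this it suffices that $aU=\hat wU$. For twins this holds by definition. Otherwise we show that $w-\hat w=w'(b-\hat b)$ kills $U$, where $b$ may be assumed deformed. If $w'$ is non-trivial, then $w'w_b=0$ unless $w_b=a$, and in that case $w'aU=w'\hat aU=0$. If $w=b$, then $w_b=\zeta a$ with $\zeta$ non-trivial, and $\zeta\hat b=0$. So $\zeta aU=\zeta bU=\zeta\cdot\zeta aU$, which is zero by nilpotence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:band}]
First let $G=L_a$. No letter is bent. The space $U$ and its images along the rung give a periodic family of solutions, with $m_i\in X_i$ by Lemma~\ref{l:cross}. So (i) follows from Lemmas~\ref{l:map} and~\ref{l:kronecker}. In $M(G,V)$, the copies of $V$ at the top and bottom of the rung form a direct summand of the Kronecker module. For ordinary $V$ this summand is part of $U$, which gives (ii).

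For other bands we use the Splitting Lemma \cite[Lemma 4.6]{CB}, in the following special case. Let $R$ be a linear relation on a finite-dimensional space $X$, with $RX=X=R^{-1}X$. Then $\bigcup_jR^j0+\bigcup_jR^{-j}0$ has a complement on which $R$ restricts to an automorphism.

Let $R$ be the relation on $X_0=X_n$ given by solutions on $[0,n]$. By (S1) all terms of such a solution lie in the $X_i$, and by Lemma~\ref{l:cross}(iii) the hypothesis of the Splitting Lemma holds. By Lemmas~\ref{l:cross}(ii) and~\ref{l:truncate}(i), and their mirror images, the two unions are $B_0^+\cap D_0^-$ and $B_0^-\cap D_0^+$. So their sum is $X_0^-$. A basis of the complement gives a periodic family of solutions, and Lemma~\ref{l:map} gives (i).

For (ii), the elements $z_i\otimes v$ form a solution by Lemma~\ref{l:solution}. Hence $z_0\otimes V\subseteq X_0$, by Lemma~\ref{l:truncate}(ii) and its mirror image. By Lemma~\ref{l:solution} again, the $V$-valued coefficient of $z_i$ is the same for all terms of any solution. So at position $0$ it vanishes on $B_0^-+D_0^-$, by Lemma~\ref{l:truncate}(i).
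\end{proof}

\section{Non-periodic words}
If $G$ is not periodic, then $F_G(M)$ is finite dimensional by Lemma~\ref{l:count}. It is a representation of a quiver of type $A$, so it is a direct sum of interval representations.

\begin{pro}
\label{p:string}
Let $G$ be a non-periodic word.
\begin{itemize}
\item[(i)] If $F_G(M)$ has a summand supported on the interval $I=[l,r]$, then the part $C$ of $G$ on $I$ is a string, and $G$ is a completion of it.
\item[(ii)] Let $(\xi_i)_{i\in I}$ be a basis of this summand, compatible with the maps. There is a homomorphism $M(G,I)\to M$ sending each $z_i$ to a representative of $\xi_i$ in $X_i$.
\item[(iii)] For any completion $(G,I)$, the interval $I$ occurs in $F_G(M(G,I))$.
\end{itemize}
\end{pro}

\begin{proof}
(i) Suppose that $G$ does not stop at $r$. By Lemma~\ref{l:cross}, the next letter is either epic with top $r$, or monic with bottom $r$ and $D<\delta$. In both cases it lies in a ladder, say of $a_R$, which is infinite to the right, and which is not continued by $a_R^{\pm1}$ at its left end. Let $\rho_R$ be the run of $G$ containing the leftmost rung. It lies to the left of $r$, and all runs to its right have length at most $|w_{a_R}|$. Unless $\rho_R$ is the first run of $G$, it is longer than $w_{a_R}$.

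Define $a_L$ and $\rho_L$ in the same way if $G$ does not stop at $l$. If both runs exist, then $\rho_L$ is not strictly to the right of $\rho_R$, for that would give
\[
|w_{a_R}|\ge|\rho_L|>|w_{a_L}|\ge|\rho_R|>|w_{a_R}|.
\]
Hence these runs lie in $C$, and the infinite ladders meet $C$ in closed ladders. Any other closed ladder of $C$ would be closed in $G$, contradicting Lemma~\ref{l:cross}(i). This proves (i).

(ii) A monic direct letter has $\beta_a$ to its right, so it lies in $\rho_R$ or to the right of $\rho_R$. Similarly a monic inverse letter lies in $\rho_L$ or to its left. So there is a position $o\in I$ such that, within $I$, the monic direct letters are to the right of $o$ and the monic inverse letters are to the left.

Choose a representative $m_r\in X_r$ of $\xi_r$. If $r$ is an epic end, then $\xi_r$ maps to zero, and by Lemma~\ref{l:cross}(iii) we can arrange that $\hat am_r=0$. Now work leftwards to $o$. To pass from the top of a letter to its bottom, apply $f$. When we pass from the bottom to the top, the letter is not monic, so $f$ maps $X^-_{\rm top}$ onto $X^-_{\rm bot}$. We can therefore choose a preimage which represents the required $\xi_i$. Do the same starting from $l$.

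The two representatives of $\xi_o$ differ by $n'+n''$, with $n'\in B_o^+\cap D_o^-$ and $n''\in B_o^-\cap D_o^+$. By (S2) and the mirror image of (S1), we can extend $n'$ to the right as a solution with terms in $B_i^+\cap D_i^-$. Likewise we can extend $n''$ to the left. Adjusting by these, we obtain a solution $(m_i)_{i\in I}$ which represents the $\xi_i$. However, at an epic end $r$ we now know only that $\hat am_r\in\delta^-$.

We correct this along the ladder of $a$ which finishes at $r$. At the top of each of its rungs, the word read to the right is $\alpha$. So by Lemma~\ref{l:twins} the letters in the rungs are not bent, and the letters $a^{-1}$ have operator $\hat a$. By Lemma~\ref{l:compare}(iii) we can choose $n_r\in\alpha^-$ with $\hat an_r=\hat am_r$. Apply the arrows of the last rung to $n_r$. We reach $wn_r\in\hat a\alpha^-$, so we can choose a preimage in $\alpha^-$ at the top of the previous rung, and so on. At the bottom of the first rung we reach an element of $\hat aM$, which is killed by the direct letter preceding the ladder, if there is one. So extension by zero gives a solution $(n_i)$ on $I$, and $n_i\in X_i^-$ by \eqref{e:small} and Lemma~\ref{l:cross}(iii). Subtract it from $(m_i)$.

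Treat $l$ in the same way. If both ends are epic, then $\rho_L$ is inverse and $\rho_R$ is direct, so neither correction affects the other end. Lemma~\ref{l:map} now applies.

(iii) Take $M=N=M(G,I)$. We claim that
\[
z_r\in D_r^+\quad\text{and}\quad z_r^*(D_r^-)=0 .
\]

Suppose that $r$ is free. Then $D_r^+=\Ker c$ and $D_r^-=\hat aN$, where $c^{-1}$ and $a$ are the letters which could follow $G$. (If one does not exist, there is nothing to prove for it.) We have $cz_r=0$ since $G$ has no closed ladders. Any rung of $a$ with bottom $r$ is twisted, so $z_r^*\hat a=0$ by \eqref{e:hat}.

Suppose that $r$ is monic, so $D_r=a\beta$. The ladder is not twisted, so $z_r^*a=0$. Hence $z_r^*$ kills $D_r^-=a\beta^-$. Let $Y$ be the span of the tops of the rungs of this ladder in $I$. On $Y$ we have $a=a^0$, and also $w=w^0$ by Lemma~\ref{l:twins}. Thus $w^{-1}a$ is nilpotent on $Y$, so $\hat aY=wY$. Therefore $Y\subseteq\beta^+$ and $z_r\in\hat a\beta^+=D_r^+$.

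Suppose that $r$ is epic, so $D_r=\alpha$. Since $\hat az_r=0$, we have $z_r\in\hat a^{-1}\delta^+=\alpha^+$. Let $j$ be the bottom of the first rung of the ladder. Then $z_j^*\hat a=0$: either $z_j^*=z_{j-1}^*c$ with $ca$ bad, or $j$ is a free end. By Lemma~\ref{l:solution} and the inclusion $w\alpha^-\subseteq\hat a\alpha^-$, induction along the ladder shows that $z_i^*(\alpha^-)=0$ at the top $i$ of each rung. This proves the claim.

The same holds at $l$. By (S1), (S2) and Lemma~\ref{l:solution}, it follows that $z_i\in X_i$ and $z_i^*(B_i^-+D_i^-)=0$ for all $i\in I$. Recall that $\hat az_i=0$ at an epic end and $z_i^*a=0$ at a monic end. So the $z_i$ define a map from the interval representation to $F_G(N)$, and the $z_i^*$ define a retraction.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $M$ be a finite-dimensional nilpotent module, and take one word $G$ from each equivalence class. For each band, Proposition~\ref{p:band} gives a map from $M(G,F_0(M))$ to $M$. For each interval summand of $F_G(M)$ with $G$ not periodic, Proposition~\ref{p:string} gives a map from $M(G,I)$ to $M$. By Lemma~\ref{l:count}, the sum of these maps sends a basis to a basis, so it is an isomorphism. Each $M(G,I)$ is a string module, or a band module by Lemma~\ref{l:exceptional}. This gives the decomposition.

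In this decomposition, the multiplicities of the summands $M(G,I)$, and of the summands $M(G,V)$ with $V$ ordinary and indecomposable, are additive isomorphism invariants of $M$. Let $N$ be one of these modules. If $N=M(G,I)$, then its own multiplicity in $N$ is at least one, by Proposition~\ref{p:string}(iii). If $N=M(G,V)$, then $V$ embeds in $F_0(N)$, by Proposition~\ref{p:band}(ii). Comparing dimensions, we see that in both cases $N$ has multiplicity one in itself and all other multiplicities are zero.

So these modules are indecomposable and pairwise non-isomorphic. By Lemma~\ref{l:exceptional}, they are the string and band modules, each listed once up to the stated equivalences. Those equivalences do give isomorphic modules, by relabelling the basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:biserial}]
By Lemma~\ref{l:identities}(i) and the defining relations, a non-trivial path is equal in $A$ to a scalar multiple of a good path with the same final arrow. More precisely, if $\pi$ is non-trivial and good, then $\pi A$ is spanned by the good paths obtained by extending $\pi$ on the right. So for an arrow $a$ the module $aA$ is uniserial, with basis the non-zero good paths with final arrow $a$.

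Suppose that $a\ne b$ have the same head and that $aA\cap bA\ne0$. This intersection is $\pi A=\pi'A$ for good paths $\pi,\pi'$ with final arrows $a,b$. So $\pi=\pi'(\lambda+\varrho)$ with $0\ne\lambda\in k$ and $\varrho\in J$. If $\pi$ and $\pi'$ had the same initial arrow, one would be a proper left multiple of the other, and nilpotence would give $\pi=0$. So their initial arrows differ. If $\pi'y$ is good, then $\pi\hat y=0$, and hence $\pi'\hat y\in\pi'J^2$. Since $\pi'J=\pi'\hat yA$, this forces $\pi'J=0$. The same conclusion is clear if there is no such $y$. Thus $\pi=\lambda\pi'$.

It follows that $\mathfrak a$ is generated by the defining relations of $\Lambda$, the good paths which are zero in $A$, and these binomials $\pi-\lambda\pi'$. All the paths involved have length at least two, so they act as in Lemma~\ref{l:module}. Hence a string or band module is killed by a good path exactly when neither the path nor its inverse occurs in the word.

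Suppose that the module is killed by $\pi-\lambda\pi'$, and that one of these paths occurs. Then both descend from the same top, on opposite sides, and their bottoms give the same summand of the module. So the word is periodic with period $\pi(\pi')^{-1}$, and $T$ acts as a prescribed scalar. This determines the module. It is an $A$-module, since some indecomposable $A$-module is not killed by $\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:growth}]
The finite words in Theorem~\ref{t:biserial}(i) form a regular language which is closed under taking subwords. So they are the labels of the paths in a finite directed graph, in which distinct edges with the same source have distinct labels. The bands in question come from the cycles of this graph.

If there are no cycles, there are only finitely many strings. If no vertex lies on two different simple cycles, there are only finitely many bands. Then in each dimension almost all indecomposables lie in the finitely many families $M(C,-)$, so $A$ is domestic. Otherwise some vertex has two cycles whose first labels differ. Their products give exponentially many words, and hence exponentially many bands.

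Finally, for modules of a fixed dimension, the dimensions of the $F_i$ are constructible functions. So an irreducible one-parameter family contains infinitely many band modules for at most one band. The number of families needed in dimension $n$ is therefore at least the number of bands of period $n$.
\end{proof}

\begin{thebibliography}{11}
\bibitem{BC} R. Bennett-Tennenhaus and W. Crawley-Boevey, \emph{Semilinear clannish algebras}, arXiv:2204.12138.
\bibitem{BR} M. C. R. Butler and C. M. Ringel, \emph{Auslander--Reiten sequences with few middle terms and applications to string algebras}, Comm. Algebra 15 (1987), 145--179.
\bibitem{CBt} W. Crawley-Boevey, \emph{Tameness of biserial algebras}, Arch. Math. 65 (1995), 399--407.
\bibitem{CB} W. Crawley-Boevey, \emph{Classification of modules for infinite-dimensional string algebras}, arXiv:1308.6410.
\bibitem{F} K. R. Fuller, \emph{Biserial rings}, in: Ring theory (Waterloo, 1978), Lecture Notes in Math. 734, Springer, 1979, 64--90.
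\bibitem{G} C. Geiss, \emph{On degenerations of tame and wild algebras}, Arch. Math. 64 (1995), 11--16.
\bibitem{GP} I. M. Gelfand and V. A. Ponomarev, \emph{Indecomposable representations of the Lorentz group}, Russian Math. Surveys 23 (1968), 1--58.
\bibitem{Ri} C. M. Ringel, \emph{The indecomposable representations of the dihedral 2-groups}, Math. Ann. 214 (1975), 19--34.
\bibitem{SW} A. Skowro\'nski and J. Waschb\"usch, \emph{Representation-finite biserial algebras}, J. Reine Angew. Math. 345 (1983), 172--181.
\bibitem{VC} R. Vila-Freyer and W. Crawley-Boevey, \emph{The structure of biserial algebras}, J. London Math. Soc. (2) 57 (1998), 41--56.
\bibitem{WW} B. Wald and J. Waschb\"usch, \emph{Tame biserial algebras}, J. Algebra 95 (1985), 480--500.
\end{thebibliography}

\end{document}
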